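\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbf Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal O}
\newcommand{\maj}{\mathrm{maj}}
\newcommand{\Tc}{T_{\mathrm{conv}}}
\newcommand{\Te}{T_{\mathrm{el}}}

\title{Leader Election in Optimal Time by\\ Finite-State Population Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study leader election in population protocols whose agents are finite automata: all $n$ agents start in the same state, and neither the states nor the rules depend on $n$. The fastest known protocol of this kind, due to Kosowski and Uzna\'nski, elects a leader with high probability in $\Oh(\log^2 n)$ parallel time. Logarithmic time has so far been achieved only with a number of states that grows with $n$.

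We show that the finite-state time complexity of the problem is $\Theta(\log n)$. For every $\eta>0$ we give a one-way protocol with randomized transitions which converges in $\Oh(\log n)$ expected parallel time, and which ends with exactly one leader with probability at least $1-n^{-\eta}$. Its main component is a sieve based on three-state approximate majority. While the majority dynamics breaks a tie, candidates are discarded at exactly twice the rate at which the bias grows, and this leaves a constant number of them. We also show that deterministic transitions suffice for the same error probability and, outside an event of polynomially small probability, the same expected time.
\end{abstract}

\section{Introduction}

Population protocols, introduced by Angluin et al.~\cite{AADFP}, describe computation by a large number of identical agents which meet in random pairs. They serve as a model of mobile sensor networks and of well-mixed chemical reactions. In the original formulation an agent is a finite automaton, so that a single set of rules has to work for populations of every size.

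A basic task in this model is to single out one agent, the \emph{leader}. A leader can synchronize the population and direct fast computations~\cite{AAEa}. Starting from identical agents, one can let every agent be a candidate and eliminate one of any two candidates that meet, but this takes linear parallel time. (Parallel time is the number of interactions divided by the number $n$ of agents.)

Two lines of work have improved on this. The first lets the number of states grow with $n$, and has led to expected time $\Oh(\log n)$ with $\Oh(\log\log n)$ states~\cite{BGK}. The second keeps the agents finite and allows a polynomially small probability of error. There the best bound has been $\Oh(\log^2n)$ since 2018~\cite{KU}. The extra factor has a simple cause. Spreading a message takes time $\Theta(\log n)$, and a tournament in which candidates announce a constant number of random bits shrinks their number only by a constant factor per message. In this work we remove the extra factor, by passing from $n$ candidates to $\Oh(1)$ candidates within a single period of length $\Oh(\log n)$.

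\subsection{Our Results}

We begin in Section~\ref{sec:lower} with a short proof that every finite-state protocol needs time $\Omega(\log n)$ to elect a leader, even if it only has to succeed with constant probability. This is a direct consequence of a density lemma of Doty~\cite{Doty}.

In Section~\ref{sec:sieve} we introduce the \emph{majority sieve}. Agents draw random signs and run approximate majority, and a candidate gives up when it observes an undecided agent. With the right ratio of rates, the expected number of candidates that remain at consensus is bounded, and with constant probability at least one remains.

Section~\ref{sec:le} contains the main result, Theorem~\ref{thm:le}. For every $\eta>0$, a finite-state protocol converges in $\Oh(\log n)$ expected parallel time and ends with a unique leader with probability at least $1-n^{-\eta}$. The protocol uses no information about $n$, and only one agent changes state in an interaction. As in~\cite{KU}, a transition may toss a bounded number of fair coins. The running time has an exponential tail on the scale $\log n$, so the high-probability bound $\Oh(\log^2n)$ of~\cite{KU} is retained. As far as we know, this is the first leader election protocol with constantly many states and expected time $o(\log^2 n)$.

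The sieve depends on an exact ratio of rates, so coins with a small constant bias would not do. In Section~\ref{sec:det} we show how deterministic finite-state agents can extract coins from the scheduler which, with high probability, are exactly fair and independent. This carries the tail bound over to deterministic transitions (Theorem~\ref{thm:det}).

\subsection{Related Work}

\paragraph{Leader election without error.}
Doty and Soloveichik~\cite{DS} proved that a finite-state protocol which never errs needs linear expected time to stabilize. Alistarh et al.~\cite{AAEGR} showed that polylogarithmic stabilization time requires $\Omega(\log\log n)$ states, and Sudo and Masuzawa~\cite{SM} proved an $\Omega(\log n)$ time bound for any number of states. A sequence of protocols, including~\cite{AG,GS,GSU,SOIKM}, ended with that of Berenbrink, Giakkoupis and Kling~\cite{BGK}, which matches both bounds. Our overall plan, to reduce the candidates to an expected constant number and then finish by coin tossing, is that of~\cite{SOIKM,BGK}. In those papers the reduction stores numbers that grow with $n$. Selection by a race between two exponential processes also appears in~\cite{BGK}, where two epidemics of different speeds select polynomially many agents.

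\paragraph{Finite-state protocols and phase clocks.}
Angluin, Aspnes and Eisenstat~\cite{AAEa} introduced a finite-state phase clock driven by a leader. They also proposed, on the evidence of simulations, a way to start without one. G\k{a}sieniec and Stachowiak~\cite{GS} proved that such a clock can be driven by a \emph{junta} of at most $n^{1-\eps}$ agents, which they select with $\Oh(\log\log n)$ states. Our clock is a variant of these. Kosowski and Uzna\'nski~\cite{KU} gave the first finite-state protocols with proven polylogarithmic time, using a decaying junta and the oscillator of Dudek and Kosowski~\cite{DK}. They also obtained error-free protocols with convergence time $\Oh(n^\eps)$. Recently, G\k{a}sieniec, Grodzicki and Stachowiak~\cite{GGS} gave a loosely-stabilizing election, which starts from arbitrary configurations, with time $\Oh(\log^2n)$ and $\Oh(\log\log n)$ states. They showed that this many states are necessary in that setting.

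\paragraph{Majority dynamics, potentials and coins.}
The three-state majority protocol and the bound on its consensus time are due to Angluin, Aspnes and Eisenstat~\cite{AAEb}. Our analysis of the sieve uses a martingale to follow a weighted sum of logarithms that is conserved in the continuous limit. Czyzowicz et al.~\cite{CGKKSU} used this technique for Lotka-Volterra protocols. Synthetic coins were developed in~\cite{AAEGR,SOIKM}, and reading a bit from the orientation of an interaction is standard. What we need in addition is a fresh string of coins in \emph{every} simulated step, without any change to the distribution of the interacting pair.

\subsection{Model and Preliminaries}

A \emph{protocol} consists of a finite set of states, an initial state, a subset of leader states and a transition rule. None of these depends on $n$. In each \emph{step}, an ordered pair $(w,v)$ of distinct agents is chosen uniformly at random, and the rule is applied to the \emph{initiator} $w$ and the \emph{responder} $v$. The rule may toss a bounded number of fair coins. The protocol is \emph{deterministic} if it tosses none, and \emph{one-way} if only the responder changes state. A configuration is \emph{silent} if no step can change it.

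The \emph{convergence time} $\Tc$ is the parallel time of the last step that changes the set of leaders. The \emph{election time} $\Te$ equals $\Tc$ if this set is eventually a fixed singleton, and is infinite otherwise. Throughout, $n$ is sufficiently large in terms of all constants.

We describe one-way protocols by lists of rules with dyadic rational \emph{rates} $\rho_i$. Let $\rho\ge1$ be a power of two with $\rho\geq\sum_i\rho_i$. A step applies rule $i$ with probability $\rho_i/\rho$, and does nothing with the remaining probability. In the analysis, steps occur at the times of a Poisson process of rate $\rho(n-1)$. For each rule $i$ and each ordered pair, the \emph{interactions} of that pair under that rule then form a Poisson process of rate $\rho_i/n$, and all these processes are independent.

The waiting times are independent of the sequence of steps, so expected parallel time is $\rho(n-1)/n$ times expected continuous time. Also, for any given $t\ge1$, at most $2\rho nt$ steps occur by time $t$ with probability $1-e^{-\Omega(n)}$. It therefore suffices to prove our upper bounds in continuous time.

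A \emph{chain} of a set of rules is a sequence of their interactions $(v_0,v_1),(v_1,v_2),\dots,(v_{l-1},v_l)$ at increasing times. A chain with $l=0$ is a single agent. A rule \emph{floods} a time interval if the interval contains a chain of this rule from every agent to every other agent. In particular, every agent is then a responder at least once.

An \emph{opinion} is a \emph{sign} $\pm1$, the \emph{blank} $0$, or the symbol $*$ for an agent that does not take part. The approximate majority rule replaces the responder's opinion $y_v$ by
\[
\maj(y_v,y_w)=\begin{cases}0&\text{if $y_v$ and $y_w$ are opposite signs},\\ y_w&\text{if $y_v=0$ and $y_w$ is a sign},\\ y_v&\text{otherwise.}\end{cases}
\]
This rule never erases the last sign. \emph{Consensus} means that all agents hold the same sign. We use the following two known bounds, on one-way epidemics and on approximate majority.

\begin{proposition}[\cite{AAEa,AAEb}]\label{prop:known}
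For every $b>0$ there is $A\ge1$ such that, with $\Delta=A\ln n$, each of the following holds with probability at least $1-n^{-b}$.
\begin{enumerate}
\item[(i)] A rule of rate $1$ floods a given interval of length $\Delta/2$.
\item[(ii)] Approximate majority at rate $1$, started from any given configuration with no $*$ and at least one sign, reaches consensus within time $\Delta/2$.
\end{enumerate}
\end{proposition}

By repetition, both flooding and consensus take $\Oh(\log n)$ expected time.

\section{A Logarithmic Lower Bound}\label{sec:lower}

\begin{theorem}[lower bound]\label{thm:lower}
Every protocol satisfies $\Pr[\Te\le\frac14\ln n]=o(1)$.
\end{theorem}

Let $\Sigma_0$ consist of the initial state. Let $\Sigma_{i+1}$ consist of $\Sigma_i$ and all states that a step between two states of $\Sigma_i$ can yield. A state is \emph{producible} if it lies in some $\Sigma_i$. The next lemma is a form of Doty's theorem~\cite{Doty}. We include a short proof.

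\begin{lemma}\label{lem:dense}
For every producible state there is a step number $t=\Oh(n)$ at which, with probability $1-e^{-\Omega(n)}$, this state is held by $\Omega(n)$ agents.
\end{lemma}

\begin{proof}
Suppose that each state of $\Sigma_i$ is held by at least $\alpha n$ agents, and run $\lfloor\beta n\rfloor$ steps, where $\beta\le\alpha/4$. These counts stay at least $\alpha n/2$. Hence each step yields a given state of $\Sigma_{i+1}\setminus\Sigma_i$ with conditional probability at least some $\pi>0$ that does not depend on $\beta$ or $n$. Each step involves an agent already used in this run with conditional probability at most $4\beta$. By Chernoff bounds, with probability $1-e^{-\Omega(n)}$ there are at least $\pi\beta n/2$ steps of the first kind and at most $8\beta^2n$ of the second. A step of the second kind destroys at most two of the new copies, so for $\beta\le\pi/64$ at least $\pi\beta n/4$ copies remain. The lemma follows by induction on $i$.
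\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If no leader state is producible, then $\Te=\infty$. Otherwise, with probability $1-o(1)$, there are $\Omega(n)$ leaders at the step given by Lemma~\ref{lem:dense}. Each of them avoids the next $t=\lceil\frac14n\ln n\rceil$ steps with probability $(1-2/n)^t=\Omega(n^{-1/2})$. These events are pairwise negatively correlated, since $\frac{(n-2)(n-3)}{n(n-1)}\le(1-2/n)^2$. By Chebyshev's inequality, with probability $1-o(1)$ at least two leaders remain after these steps.
\end{proof}

\section{The Majority Sieve}\label{sec:sieve}

\begin{definition}
In the \emph{majority sieve}, every agent starts at time $0$ with opinion $*$ and a \emph{ticket}. At its \emph{entry time}, an agent replaces $*$ by an independent uniformly random sign. There are two rules:
\begin{itemize}
\item at rate $1$: $y_v\gets\maj(y_v,y_w)$;
\item at rate $2$: if $y_w=0$, then $v$ loses its ticket.
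\end{itemize}
The entry times are finite and distinct. They may be random, but are independent of the signs and of the interactions of these two rules.
\end{definition}

Let $n_+(t)$, $n_-(t)$ and $n_0(t)$ count the opinions $+1$, $-1$ and $0$, and let $m(t)$ be their sum. Let $\tau$ be the time of consensus, which is almost surely finite. Let $Z$ be the number of tickets at time $\tau$; no ticket is lost later. Put
\[
\Lambda(t)=\int_0^t\frac{n_0(s)}n\,ds,\qquad W=ne^{-2\Lambda(\tau)},\qquad \kappa=\int_0^\infty\frac{m(s)}n\,\one[m(s)<n/2]\,ds .
\]

\begin{theorem}[survivors of the sieve]\label{thm:sieve}
There are absolute constants $B_1,B_2,\dots$, $C_0\ge1$ and $c_0\in(0,1]$ such that:
\begin{enumerate}
\item[(i)] $\E W^k\le B_k$ for every integer $k\ge1$;
\item[(ii)] $\E\big[Z\,\one[\tau\le n]\big]\le C_0$;
\item[(iii)] if $\E\kappa\le1$, then $\Pr[Z\ge1]\ge c_0$.
\end{enumerate}
\end{theorem}

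The intuition is as follows. In the continuous limit, the bias $D=n_+-n_-$ grows at relative rate $n_0/n$, and the number $z$ of tickets decays at relative rate $2n_0/n$. So $\ln z+2\ln|D|$ is conserved, however $n_0$ behaves. At the start $z=n$ and $|D|$ is of order $\sqrt n$. At the end $|D|=n$, so $z$ is of order $1$. The proof shows that all the noise of the finite population has the same order of effect as the initial signs.

\begin{proof}
Condition on the entry times. The bias $D$ changes, always by $\pm1$, at three kinds of events. \emph{Entries} change it by zero on average. \emph{Erasures} of $+1$ and of $-1$ occur at the same rate $n_+n_-/n$. \emph{Adoptions} of $\pm1$ by blank agents occur at rate $n_0n_\pm/n$. Thus the drift of $D$ is $Dn_0/n=D\Lambda'$, and
\[
M(t)=D(t)\,e^{-\Lambda(t)}
\]
is a bounded martingale. It is zero before the first entry and constant after $\tau$. Since $|D(\tau)|=n$, we have $W=M(\tau)^2/n$. The total quadratic variation $[M]$ is the sum of $e^{-2\Lambda(t)}$ over the times $t$ of all events of the three kinds.

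Let $Q(t)$ be the contribution of adoptions up to time $t$ to this sum, and let $Q=Q(\tau)$. Entries contribute at most $n$. The number of erasures minus the number of adoptions is $n_0\le n$, so the $(n+i)$-th erasure comes after the $i$-th adoption. As $\Lambda$ is non-decreasing, erasures contribute at most $n+Q$. Hence
\begin{equation}\label{eq:qv}
[M]\le2n+2Q.
\end{equation}
The total rate $\nu(t)$ of adoptions is at most $n_0(t)=n\Lambda'(t)$. The process
\[
\exp\Big(Q(t)-\int_0^t\big(\exp(e^{-2\Lambda(s)})-1\big)\nu(s)\,ds\Big)
\]
is a non-negative local martingale starting from $1$. Since $e^u-1\le2u$ on $[0,1]$, the integral is at most $\int_0^\infty 2n\Lambda'e^{-2\Lambda}\,ds\le n$. Therefore $\E e^{Q}\le e^n$, and $\E e^{Q/n}\le e$ by Jensen's inequality. By~\eqref{eq:qv}, $\E[M]^k=\Oh(n^k)$ for each $k$. The Burkholder-Davis-Gundy inequality~\cite[Theorem~26.12]{Kal} bounds $\E M(\tau)^{2k}$ by $\E[M]^k$ times a constant depending only on $k$. This proves (i), uniformly in the entry times.

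Given the whole history of opinions, tickets are lost independently. Agent $v$ loses its ticket at rate $2(n_0-\one[y_v=0])/n$, so it keeps the ticket with a probability $q_v$ satisfying
\[
W/n\le q_v\le e^{2\tau/n}\,W/n.
\]
The upper bound gives (ii), with $C_0=\max\{1,e^2B_1\}$.

For (iii), note that $n_0\le m$, so $\Lambda\le\kappa$ at each of the first $\lceil n/2\rceil$ entries. Averaging also over the entry times and using Jensen's inequality, we get
\[
\E W=\tfrac1n\E[M]\ge\tfrac12\E e^{-2\kappa}\ge\tfrac12e^{-2}.
\]
By the Paley-Zygmund inequality, $W\ge e^{-2}/4$ with probability at least $e^{-4}/(16B_2)$. Given the opinions, the probability that $Z=0$ is at most $(1-W/n)^n\le e^{-W}$. This proves (iii).
\end{proof}

\section{The Leader Election (LE) Protocol}\label{sec:le}

\begin{theorem}[finite-state election in logarithmic time]\label{thm:le}
For every $\eta>0$ there are a one-way protocol and a constant $C$ such that:
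\begin{enumerate}
\item[(i)] $\E\Tc\le C\ln n$;
\item[(ii)] $\Pr[\Te>t\ln n]\le Ce^{-t/C}+n^{-\eta}$ for all $t\ge0$; in particular, the protocol ends with exactly one leader with probability at least $1-n^{-\eta}$;
\item[(iii)] the protocol becomes silent in $\Oh(\log^2n)$ expected parallel time.
\end{enumerate}
\end{theorem}

A single sieve may leave no candidate, or several. We therefore work in rounds of length $\Oh(\log n)$, separated by a phase clock. In a round that starts without leaders, the survivors of a new sieve become leaders. In any other round the leaders toss coins, and those with tails resign if somebody has heads. A constant expected number of rounds suffices.

The difficulty lies in starting the clock. It needs a small junta, but initially every agent is in the junta, and the clock quickly becomes inconsistent. We use one further copy of approximate majority as a \emph{timer}. Its blank agents slowly thin out the junta and rapidly reset everything else. When the timer reaches consensus, the blanks are gone for good, and they leave a small junta and a clean population.

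\begin{definition}
The protocol LE has parameters $\delta,\gamma,\mu,K$. An agent stores a timer opinion $x$, initially $*$, a junta bit $j$, initially $1$, and six \emph{working variables}:
\begin{center}
\begin{tabular}{lll}
variable & range & initial value\\\hline
phase $p$ & $\Z_{4K}\cup\{\bot\}$ & $0$\\
activity bit $a$ & $\{0,1\}$ & $1$\\
sieve opinion $y$ & $\{+1,-1,0,*\}$ & $*$\\
ticket $z$ & $\{0,1\}$ & $1$\\
rank $\ell$ & $\{0,1,2\}$ & $0$\\
highest rank heard $f$ & $\{0,1,2\}$ & $0$
\end{tabular}
\end{center}
An agent is a leader if $\ell>0$. It is \emph{resting} if $0\le p<2K$, \emph{busy} if $2K\le p<4K$, and \emph{halted} if $p=\bot$. It is a \emph{driver} if it is not halted and $j=a=1$. The rules for initiator $w$ and responder $v$ are as follows.
\begin{enumerate}
\item[R1] (rate $1$) If $x_v=*$, set $x_v$ to a random sign.
\item[R2] (rate $1$) Set $x_v\gets\maj(x_v,x_w)$.
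\item[R3] (rate $\delta$) If $x_w=0$, set $j_v\gets0$.
\item[R4] (rate $\mu$) If $x_w=0$, \emph{reset} all working variables of $v$ to their initial values.
\item[R5] (rate $1$) If either agent is halted, or their phases are at cyclic distance more than $K$, set $(p_v,y_v,f_v)\gets(\bot,*,0)$. Otherwise, if $p_w-p_v\in\{1,\dots,K\}$ modulo $4K$, set $p_v\gets p_w$. Otherwise, if $p_w=p_v$ and $v$ is a driver, set $p_v\gets p_v+1$.
\item[R6] (rate $1$) Set $y_v\gets\maj(y_v,y_w)$.
\item[R7] (rate $2$) If $y_w=0$, set $z_v\gets0$.
\item[R8] (rate $1$) If $v$ is busy, set $f_v\gets\max\{f_v,f_w\}$.
\end{enumerate}
Rule R5 has two side effects.
\begin{itemize}
\item If $v$ turns from resting to busy, it \emph{opens a round}. It sets $y_v$ to a random sign. If it is a leader, it takes rank $2$ for the sign $+1$ and rank $1$ for the sign $-1$. Then it sets $f_v\gets\ell_v$.
\item If $v$ turns from busy to resting, it \emph{closes a round}. If $f_v=0$, it sets $\ell_v\gets z_v$; otherwise, if $\ell_v<f_v$, it sets $\ell_v\gets0$. Then it sets $(y_v,z_v,f_v)\gets(*,1,0)$. Finally, with probability $\gamma$, it sets $a_v\gets0$.
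\end{itemize}
\end{definition}

In every reachable configuration, $y_v\ne*$ if and only if $v$ is busy.

We fix the constants in the following order. Let $b=\lceil\eta\rceil+10$, and take $A$ and $\Delta=A\ln n$ from Proposition~\ref{prop:known}. Choose negative powers of two $\delta\le1/(8A)$ and $\gamma\le c_0/(16b)$, and put $\eps=\delta/17$. Finally, choose an integer $\mu\ge8(b+2+5A)$ and an even integer $K\ge2(b+1+2A)/\eps$.

\subsection{Technical lemmas}

For a set $J$ of agents, the \emph{$J$-weight} of a chain is the number of its interactions whose responder lies in $J$.

\begin{lemma}\label{lem:chains}
Fix a time interval of length at most $\Delta$.
\begin{enumerate}
\item[(i)] The expected number of chains of R5--R8 in it is at most $n^{1+5A}$.
\item[(ii)] For a fixed set $J$ with $|J|\le n^{1-\eps}$, the probability that it contains a chain of R5 of $J$-weight more than $K/2$ is at most $n^{-b}$.
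\end{enumerate}
\end{lemma}

\begin{proof}
For rules of total rate $\omega$, the expected number of chains through given agents $v_0,\dots,v_l$ is at most $(\omega\Delta/n)^l/l!$. Summing over the agents and over $l$, with $\omega=5$, gives $ne^{5\Delta}$, which is (i). For (ii), take $\omega=1$ and count a chain of weight $k$ with multiplicity $n^{\eps k}$. Since $\sum_vn^{\eps\one[v\in J]}\le2n$, the expected total is at most $ne^{2\Delta}=n^{1+2A}$. Markov's inequality and the choice of $K$ give the claim.
\end{proof}

Call a configuration \emph{ready} if the timer opinions are in consensus, the junta $J=\{v:j_v=1\}$ satisfies $\sqrt n\le|J|\le n^{1-\eps}$, all phases lie in $\{0,\dots,K/2\}$, and all other working variables have their initial values. Put $t_0=\frac1{16}\ln n$ and $t_1=t_0+\Delta\le 2\Delta$. The second sentence of the next lemma is needed only in Section~\ref{sec:det}.

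\begin{lemma}[start-up]\label{lem:start}
With probability $1-\Oh(n^{-b})$, the configuration at time $t_1$ is ready. This remains true if every agent sleeps until its own fixed time in $[0,t_0]$, and interactions involving a sleeping agent are discarded.
\end{lemma}

\begin{proof}
\emph{The timer.} The variables $x$ evolve like the opinions of a sieve whose entry times are determined by R1. Let $\Lambda$, $\tau$ and $W$ refer to this process. By Proposition~\ref{prop:known}, with probability $1-\Oh(n^{-b})$ all agents enter by time $t_0+\Delta/2$ and $\tau\le t_1$. By Theorem~\ref{thm:sieve}(i),
\[
\Pr[\Lambda(\tau)<\tfrac14\ln n]=\Pr[W>\sqrt n]\le B_{2b}\,n^{-b}.
\]
Condition on a history of the timer with $\tau\le t_1$ and $\Lambda(\tau)\ge\frac14\ln n$. The interactions of R3--R8 are independent of it. Let $\sigma$ be the first time at which $\Lambda=\frac18\ln n$. Since $\Lambda(t)\le t$, we have $t_0<\sigma<t_1$, and
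\[
\Lambda(\sigma)-\Lambda(t_0)\ge\tfrac1{16}\ln n,\qquad\Lambda(t_1)-\Lambda(\sigma)\ge\tfrac18\ln n.
\]

\emph{The junta.} Agents leave the junta independently. Each belongs to the junta $J^*$ at time $\sigma$ with probability at most $\exp(-\delta(\frac1{16}\ln n-\Delta/n))\le2n^{-\delta/16}$. Here the term $\Delta/n$ accounts for an agent not meeting itself. Each belongs to the junta $J\subseteq J^*$ at time $t_1$ with probability at least $e^{-2\delta\Delta}\ge n^{-1/4}$. By Chernoff bounds, $\sqrt n\le|J|\le|J^*|\le n^{1-\eps}$ with probability $1-n^{-\omega(1)}$. The set $J^*$ is independent of R5. By Lemma~\ref{lem:chains}(ii), we may therefore also assume that all chains of R5 in $[\sigma,t_1]$ have $J^*$-weight at most $K/2$.

\emph{The working variables.} Mark all agents at time $\sigma$. Afterwards, a reset removes the responder's mark, and in an interaction of R5--R8 a marked initiator marks the responder. If some agent is marked at time $t_1$, then its mark was passed along a chain of R5--R8 in $[\sigma,t_1]$, and no agent of the chain was reset while it was the current carrier. Given the chain, this has probability at most
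\[
\exp\big(-\mu(\tfrac18\ln n-\Delta/n)\big)\le2n^{-\mu/8}.
\]
By Lemma~\ref{lem:chains}(i) and the choice of $\mu$, no agent is marked at time $t_1$ with probability $1-\Oh(n^{-b})$.

We claim that every unmarked agent $v$ has the following property. Its phase is an integer no larger than the $J^*$-weight of some chain of R5 that has led to $v$ since time $\sigma$, and its other working variables have their initial values. This holds just after a reset. If the responder of an interaction of R5--R8 is unmarked afterwards, then both agents were unmarked before. In that case R6--R8 have no effect. Under R5, both phases lie in $\{0,\dots,K/2\}$, so the new phase is $p_v$, $p_w$ or $p_w+1$, the last only if $v\in J^*$. In the last two cases we extend the chain of $w$ by this interaction. The new phase is thus again at most $K/2$, and no round is opened. This proves the claim and the lemma.
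\end{proof}

To bound expectations on rare bad events, we need a crude estimate whose exponent does not depend on the parameters.

\begin{lemma}\label{lem:crude}
From any reachable configuration, LE becomes silent in expected time $\Oh(n^4)$. Consequently, this time has second moment $\Oh(n^8)$.
\end{lemma}

\begin{proof}
The timer reaches consensus in expected time $\Oh(\log n)$. Afterwards R1--R4 have no effect, and no new drivers appear.

Let $v$ be a driver and $w$ another agent. With probability at least $n^{-4}$, the next two interactions of R5 are $(v,w)$ and $(w,v)$. After the first, $w$ is halted or is between $0$ and $K$ phases ahead of $v$. So the second halts or advances $v$. Hence, while drivers exist, one of them halts or advances within expected time $\Oh(n^3)$. A driver closes a round at least once in any $4K$ advances, so it makes $\Oh(K/\gamma)$ advances in expectation. All drivers therefore disappear in expected time $\Oh(n^4)$.

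From then on, no new phase other than $\bot$ appears. While two phases in use are at distance more than $K$, some agent halts at rate at least $1/n$. So after expected time at most $n$, either some agent is halted, or all phases are pairwise within distance $K$. In the first case $\bot$ spreads to everyone. In the second, the phases lie on an arc of length $K$ of the cycle $\Z_{4K}$, and the foremost one spreads to everyone. Both take expected time $\Oh(\log n)$.

The configuration is now silent unless all agents are busy. In that case the opinions $y$ are all blank, or they reach consensus in expected time $\Oh(\log n)$. After one further flood by each of R7 and R8, the configuration is silent.

Since the bound holds from every reachable configuration, Markov's inequality gives a geometric tail on the scale $n^4$, and hence the second moment.
\end{proof}

\subsection{Analysis of the rounds}

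We now start from a ready configuration with junta $J$, and measure time from this moment. Only R5--R8 have any effect.

We draw the coins in advance. Let $\xi_{v,r}$ be the sign that $v$ uses when it opens a round for the $r$-th time. Let $G_v$ be the number of the closing at which $v$ first sets $a_v\gets0$. The variables $G_v$ are independent and geometric with parameter $\gamma$. Put $G=\max_{v\in J}G_v$ and $r_0=\lceil(2b/c_0)\ln n\rceil$. We have $\Pr[G_v\ge r_0]=(1-\gamma)^{r_0-1}\ge n^{-1/4}$ and $|J|\ge\sqrt n$. Together with a union bound for the upper tail, this shows that with probability $1-\Oh(n^{-b})$,
\begin{equation}\label{eq:G}
r_0\le G\le\lceil(b+1)\gamma^{-1}\ln n\rceil.
\end{equation}
We condition on values $G_v$ satisfying~\eqref{eq:G}.

We first define an idealized process, which makes sense on all executions, and then show that LE follows it with high probability. Give each agent an integer \emph{height} $h_v$, initially $p_v$. At an interaction $(w,v)$ of R5, if $h_w>h_v$, set $h_v\gets h_w$. If instead $h_w=h_v<4KG_v$ and $v\in J$, increase $h_v$ by one. As long as all heights stay within $K$ of each other, no agent halts, $p_v=h_v\bmod4K$, and $a_v=1$ exactly when $h_v<4KG_v$.

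The maximum height grows in unit steps and almost surely ends at $4KG$. For $1\le r\le G$, let $\theta_r$ and $\theta_r'$ be the times at which it reaches $(4r-2)K$ and $4rK$, respectively. Let $S_r$ be the sieve that starts at time $\theta_r$ and uses the interactions of R6 and R7, and in which $v$ enters with sign $\xi_{v,r}$ as soon as $h_v\ge(4r-2)K$. Let $e_r$ be the time of its last entry. Define sets of agents $L_0=\emptyset,L_1,\dots,L_G$ as follows.
\begin{itemize}
\item If $L_{r-1}=\emptyset$, then $L_r$ is the set of ticket holders of $S_r$ at time $\theta_r'$.
\item Otherwise $L_r=\{v\in L_{r-1}:\xi_{v,r}=+1\}$ if this set is non-empty, and $L_r=L_{r-1}$ if it is empty.
\end{itemize}
Let $\mathcal E_r$ be the event that $S_r$ reaches consensus by time $\min\{\theta_r',\theta_r+2\Delta\}$.

\begin{lemma}[synchronization]\label{lem:sync}
With probability $1-\Oh(n^{-b}\log n)$, the following hold for all $1\le r\le G$.
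\begin{enumerate}
\item[(i)] The event $\mathcal E_r$ occurs.
\item[(ii)] Every agent closes its $r$-th round by time $(4Kr+1)\Delta$, and is a leader just after this closing if and only if it belongs to $L_r$.
\end{enumerate}
On the same event, every agent closes exactly $G$ rounds, and LE is silent at time $(4KG+1)\Delta$.
\end{lemma}

\begin{proof}
Consider the windows $[i\Delta,(i+1)\Delta)$ for $0\le i\le4KG$. Assume that R5 floods both halves of each window, and that no window contains a chain of R5 of $J$-weight more than $K/2$. Assume also, for each $r\le G$, that R8 floods $[e_r,e_r+\Delta/2]$ and that $S_r$ is in consensus at the end of this interval. The times $e_r$ depend only on R5. So by Proposition~\ref{prop:known}, Lemma~\ref{lem:chains}(ii) and~\eqref{eq:G}, these assumptions hold with the stated probability.

Let $H_i$ be the maximum height at time $i\Delta$. For each window we have
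\begin{equation}\label{eq:clock}
\min_vh_v\big((i+\tfrac12)\Delta\big)\ge H_i,\qquad \min\{H_i+1,4KG\}\le H_{i+1}\le H_i+K/2.
\end{equation}
The first inequality follows from flooding. For the second, a junta member with $G_v=G$ is a responder in the second half of the window. At that moment either some height already exceeds $H_i$, or all heights equal $H_i$ and this agent advances, provided $H_i<4KG$. For the third, by induction over the interactions of the window, $h_v-H_i$ is at most the $J$-weight of some chain in the window that ends at $v$.

During window $i\ge1$ all heights lie in $[H_{i-1},H_{i+1}]$, and during window $0$ they lie in $[0,K]$. So they stay within $K$ of each other, and the phases follow the heights. By~\eqref{eq:clock}, all heights are at least $4Kr$ at time $(4Kr+1)\Delta$. For $r=G$ they all equal $4KG$. All agents are then resting in phase $0$ and there is no driver, so the configuration is silent.

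Fix $r\le G$ and let $\theta_r$ lie in window $i$. Then $i\le(4r-2)K$ and $H_i\le(4r-2)K\le H_{i+1}$. By~\eqref{eq:clock}, $e_r\le(i+\frac32)\Delta$ and $H_{i+2}<4rK$. Hence
\begin{equation}\label{eq:timing}
e_r+\Delta/2\le(i+2)\Delta\le\min\{\theta_r',\theta_r+2\Delta\},
\end{equation}
which proves (i).

We identify the leaders by induction on $r$. Suppose that just before $\theta_r$ all agents are resting with $(y,z,f)=(*,1,0)$, and that the set of leaders is $L_{r-1}$. This holds for $r=1$. During $[\theta_r,\theta_r')$ nobody closes a round, so the variables $y$ and $z$ evolve exactly as in $S_r$. By~\eqref{eq:timing}, before $\theta_r'$ all agents are busy, the opinions are in consensus, and every $f_v$ equals the largest rank in the population. There are no blanks from then until the next round is opened, so no ticket is lost in this period. The closing rule therefore makes exactly the agents of $L_r$ leaders. Since heights differ by at most $K$, all agents close round $r$ before anyone opens round $r+1$. This restores the hypothesis.
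\end{proof}

\begin{lemma}[number of rounds]\label{lem:rounds}
Let $\beta=2C_0/c_0$. For $0\le r\le G$,
\[
\Pr\big[\,|L_r|\ne1,\ \mathcal E_1\cap\dots\cap\mathcal E_r\big]\le\beta e^{-c_0r/2}.
\]
\end{lemma}

\begin{proof}
Put $\varphi(0)=\beta$ and $\varphi(i)=i-1$ for $i\ge1$, and let $\Phi_r=\varphi(|L_r|)\,\one[\mathcal E_1\cap\dots\cap\mathcal E_r]$. Condition on all interactions up to the stopping time $\theta_r$ and on the signs of earlier rounds. This determines $L_{r-1}$ and $\Phi_{r-1}$. We show that the conditional expectation of $\Phi_r$ is at most $(1-c_0/2)\Phi_{r-1}$.

If $|L_{r-1}|=i\ge1$, then $\E\varphi(|L_r|)=i/2+i2^{-i}-1\le(i-1)/2$, as required.

Let $L_{r-1}=\emptyset$. The entry times of $S_r$ depend only on R5, so Theorem~\ref{thm:sieve} applies. An agent that has not entered does so at the latest when it responds under R5 to one that has. So the number of entered agents goes from $i$ to $i+1$ at rate at least $i(n-i)/n$, and it equals $1$ at time $\theta_r$. Thus
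\[
\E\kappa\le\sum_{1\le i<n/2}\frac in\cdot\frac n{i(n-i)}\le1.
\]
On $\mathcal E_r$, the sieve lasts for time $\tau\le2\Delta\le n$, and $|L_r|=Z$. Therefore
\[
\E\big[\varphi(|L_r|)\one[\mathcal E_r]\big]\le\beta\Pr[Z=0]+\E\big[Z\one[\tau\le n]\big]\le\beta(1-c_0)+C_0=(1-c_0/2)\beta.
\]
It follows that $\E\Phi_r\le\beta(1-c_0/2)^r$. Since $\varphi(i)\ge1$ for $i\ne1$, Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:le}]
Let $\mathcal A$ be the event that the configuration at time $t_1$ is ready, that~\eqref{eq:G} holds, and that the conclusions of Lemma~\ref{lem:sync} hold. Its complement has probability $\Oh(n^{-b}\log n)$.

On $\mathcal A$, let $\hat r$ be the first $r$ with $|L_r|=1$, or $G$ if there is none. After time $t_1$, an agent gains or loses leadership only when it closes a round, and a singleton $L_r$ never changes. So the set of leaders is final by time $t_1+(4K\hat r+1)\Delta$. By Lemma~\ref{lem:rounds}, $\E[\hat r\,\one[\mathcal A]]\le\sum_{r\ge0}\beta e^{-c_0r/2}=\Oh(1)$. Also, on $\mathcal A$ the protocol is silent by time $\Oh(\log^2n)$. By Lemma~\ref{lem:crude} and the Cauchy-Schwarz inequality, the complement of $\mathcal A$ contributes $\Oh\big(\sqrt{n^{8-b}\log n}\big)=o(1)$ to the expected time to silence, and hence also to the expected convergence time. This proves (i) and (iii).

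For $r\le r_0$, the probability that a unique permanent leader has not been elected by time $t_1+(4Kr+1)\Delta$ is at most $\beta e^{-c_0r/2}+\Oh(n^{-b}\log n)$. For $r=r_0$ the first term is at most $\beta n^{-b}$, which covers all later times. This proves (ii).
\end{proof}

The proofs of (ii), and of silence by time $\Oh(\log^2n)$ on $\mathcal A$, use the period before $t_1$ only through Lemma~\ref{lem:start}. Both statements therefore also hold with sleeping agents.

\section{Deterministic Transitions}\label{sec:det}

\begin{theorem}[election without coins]\label{thm:det}
For every $\eta>0$ there are a deterministic protocol and a constant $C$ such that $\Pr[\Te>t\ln n]\le Ce^{-t/C}+n^{-\eta}$ for all $t\ge0$.
\end{theorem}

In particular, the event $\Te\le C\eta\ln^2n$ has probability $1-\Oh(n^{-\eta})$, and conditioned on it the expected election time is $\Oh(\log n)$.

We run LE on a small constant fraction of the agents, which collect random bits by meeting the others. An agent may take part in many simulated steps before it obtains new bits, so it has to reuse old ones. However, if independent uniform words are placed on the vertices of a forest, then their sums along the edges are still independent and uniform. Only cycles cause dependence. We move the words between agents in such a way that dependence requires many cycles in one small connected set of steps, which is unlikely.

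Take LE for the error exponent $\eta+1$. Let $g\geq 1$ be the number of coins it needs per step, including those that select the rule. A \emph{word} is an element of $\Z_2^g$. Put $q=\lceil\eta\rceil+2$, $P=2q+1$ and $d=gP^2$, and choose an integer $\lambda$ with $2^\lambda\ge162d$.

\begin{definition}
An agent of the deterministic protocol is \emph{unassigned} with a level in $\{0,\dots,\lambda-1\}$, or a \emph{helper}, or a \emph{core} agent. All agents start unassigned at level $0$. A core agent holds a state of LE, initially the initial one. It also holds an initially empty buffer of bits, and a table of words with slots $(i,s)\in\Z_P^2$. The leaders are the core agents that are leaders of LE. Only the following steps have an effect.
\begin{enumerate}
\item When two unassigned agents of equal level meet, the responder becomes a helper and the initiator moves up one level. On reaching level $\lambda$ it becomes a core agent. An unassigned agent that meets a helper becomes a helper.
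\item When a core agent meets a non-core agent, it appends to its buffer one bit, which says whether it was the initiator. When the buffer has $d$ bits, the agent \emph{refreshes}: it overwrites its table with the buffer and empties the buffer. A core agent is \emph{awake} from its first refresh on.
\item When two awake core agents meet, they perform a \emph{simulated step} of LE. Its coins are the sum of the $2P$ words \emph{read} from the slots $(i,0)$, $i\in\Z_P$, of both agents. Then all their words move simultaneously. The word in slot $(i,s)$ goes to slot $(i,s+1)$ of the other agent if $s=i$, and to slot $(i,s+1)$ of the same agent otherwise.
\end{enumerate}
\end{definition}

We let every ordered pair meet at rate $1/n$. The history of the roles depends only on meetings of two non-core agents, and we condition on it. A core agent accounts for $2^\lambda$ agents, so the final number $N$ of core agents is at most $2^{-\lambda}n\le n/2$. Each core agent thus receives bits at the times of a Poisson process of intensity at least $1$. These processes are independent of one another and of the meetings between core agents.

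The \emph{schedule} is the list of all meetings and their times, with the orientation hidden whenever exactly one of the two agents is core. It determines all refreshes, all simulated steps and the routes of all words. Given the schedule, the words written by refreshes are independent and uniform.

Define a multigraph $\mathcal H$ whose nodes are the simulated steps up to time $n$. Two consecutive simulated steps of an agent are joined by an edge, called a \emph{wire}, if that agent does not refresh between them. A node has at most one incoming and one outgoing wire for each of its two agents, and words travel along wires. Call the schedule \emph{sparse} if every connected subgraph of $\mathcal H$ with $k$ nodes has fewer than $k+q$ wires.

\begin{lemma}\label{lem:coins}
Given a sparse schedule, the coins of the simulated steps up to time $n$ are independent and uniform.
\end{lemma}

\begin{proof}
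We regard written words as distinct objects, even if their values coincide. The first index of a word's slot never changes; call it the \emph{type} of the word. For $i\in\Z_P$, let $\Gamma_i$ be the multigraph on the words of type $i$ in which each simulated step joins the two words of type $i$ that it reads.

Fix a simulated step $e$. Suppose that for some $i$ it joins two different components of the graph formed in $\Gamma_i$ by the earlier steps. Adding a fixed element of $\Z_2^g$ to all words of one of these components preserves the distribution of the words and all earlier coins, and shifts the coins of $e$ by that element. So the coins of $e$ are uniform given the earlier ones.

It remains to exclude that $e$ closes a cycle in every $\Gamma_i$. Suppose it does, and choose for each $i$ a simple cycle consisting of $e$ and earlier steps. Each word on this cycle is read by two steps of the cycle, and travels between them along a path of at least $P$ wires. Let $\mathcal C$ be the union of all these paths, over all $i$. It is connected, since each cycle gives a closed walk through $e$. The two words of one type that are read in a step arrive on different wires and leave on different wires. Hence every node of $\mathcal C$ has degree at least $2$.

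Let $u$ be the initiator of $e$. Trace back, for $P$ wires, the words that $e$ reads from $u$. The word of type $0$ stays with $u$ through the preceding steps $e_1,\dots,e_{P-1}$ of $u$, numbered backwards in time. So $\mathcal C$ contains both wires of $u$ at each $e_l$. For $1\le l\le P-1$, the word of type $P-l$ stays with $u$ back to $e_l$. There it came from slot $(P-l,P-l)$ of the other agent, so $\mathcal C$ also contains the incoming wire of that agent at $e_l$. Thus $P-1=2q$ nodes of $\mathcal C$ have degree at least $3$. The number of wires of $\mathcal C$ then exceeds its number of nodes by at least $q$, contrary to sparsity.
\end{proof}

\begin{lemma}\label{lem:sparse}
The schedule is sparse with probability $1-\Oh(n^{1-q})$.
\end{lemma}

\begin{proof}
If it is not, then for some $k$ the graph $\mathcal H$ contains a tree on $k$ nodes together with $q+1$ further wires between these nodes. We bound the expected number of such subgraphs.

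A node has two \emph{sides}, initiator and responder, and each side has an incoming and an outgoing port. The \emph{shape} of a subgraph records which ports are joined, but not the agents or the times. To describe a rooted tree, it is enough to say for each port whether it leads to a child, and if so to which of the child's two ports of the opposite direction. So there are at most $3^{4k}(2k)^{2q+2}$ shapes.

Fix a shape. Wires go forward in time, so the $k+q$ wires link the $2k$ sides into $k-q\ge1$ paths. The agent is the same along each path, which leaves at most $N^{k-q}$ choices of agents. For each choice, the $k$ meetings have joint intensity $n^{-k}$ in their times.

A wire of duration $t$ requires its agent to receive fewer than $d$ bits during it. This has probability at most $\psi(t)=\Pr[\mathrm{Poisson}(t)<d]$, and $\int_0^\infty\psi(t)\,dt=d$. Distinct wires of one agent occupy disjoint time intervals, so only times with this property need to be counted. For such times, the requirements of the $k-1$ tree wires are independent of one another and of the meetings. Integrating over the time of the root and the durations of the tree wires gives a factor of at most $nd^{k-1}$.

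Since $N/n\le2^{-\lambda}\le1/(162d)$, the expected number of subgraphs is at most
\[
\sum_{k>q}81^k(2k)^{2q+2}N^{k-q}n^{1-k}d^{k-1}\le n^{1-q}\,2^{\lambda q}\sum_{k>q}(2k)^{2q+2}\,2^{-k}=\Oh(n^{1-q}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
The roles alone form a protocol in which the core state is producible and permanent. By Lemma~\ref{lem:dense}, $N=\Omega(n)$ with probability $1-e^{-\Omega(n)}$. Each of the first $\lfloor n/8\rfloor$ steps joins two unused agents with conditional probability at least $1/2$, and then creates a helper. So with probability $1-e^{-\Omega(n)}$ there are at least $n/20$ helpers at time $1$. From then on, each unassigned agent meets a helper at rate at least $1/10$. Thus, with probability $1-\Oh(n^{-q})$, all roles are final by time $1+10(q+1)\ln n$, and all core agents are awake by time $13(q+1)\ln n$. Condition on roles and wake-up times with these properties.

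Consider first the process in which the simulated steps use fresh fair coins. It is LE on $N$ agents with sleeping agents, where time $t$ corresponds to time $tN/(\rho n)$ of LE. This factor is bounded below by a positive constant and above by $2^{-\lambda}$. Since $2^\lambda\ge162(2q+1)^2\ge416(q+1)$ and $\ln n\le2\ln N$, all core agents are awake by time $\frac1{16}\ln N$ of LE. By the observation that ends Section~\ref{sec:le}, this process satisfies the required tail bound with error term $\Oh(n^{-\eta-1})$. With probability $1-\Oh(n^{-\eta-1})$, its configuration of LE states is silent by time $\Oh(\log^2n)<n$.

By Lemma~\ref{lem:coins}, the deterministic protocol can be coupled with this process so that they agree up to time $n$ whenever the schedule is sparse. Once the configuration of LE states is silent, later coins do not matter. By Lemma~\ref{lem:sparse}, the total probability of the exceptional events is $\Oh(n^{-\eta-1})\le n^{-\eta}$, and the theorem follows.
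\end{proof}

We end with a remark on the probability of error. Our protocols fail with positive probability, for instance when the timer eliminates the whole junta. For a protocol that becomes silent as quickly as LE, some error is unavoidable by the lower bound of Doty and Soloveichik~\cite{DS}. Kosowski and Uzna\'nski~\cite{KU} ask whether a finite-state protocol that never errs can converge in polylogarithmic time while stabilizing much later. That is a separate question, which our results do not address.

\end{document}
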